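# A power saving for the greatest prime factor of terms of binary recurrence sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stewart proved that the $n$-th term of a non-degenerate binary recurrence sequence has a prime factor exceeding $n\exp(\log n/104\log\log n)$ for almost all $n$, and for all large $n$ under a multiplicative dependence condition. We replace this bound by $n^{1.001}$ in both theorems, with a power-saving estimate for the exceptional set. We also show that $2^n-1$ has a prime factor exceeding $n^{1.002}$ for all large $n$. The main step is a power saving in $p$ for $p$-adic linear forms in logarithms, obtained by taking auxiliary numbers from Golod–Shafarevich towers. The results are unconditional and effective.

## 1. Introduction

Let $(u_n)_{n\ge0}$ be a sequence of integers satisfying a second order linear recurrence whose characteristic polynomial is monic with integer coefficients and has distinct roots $\alpha,\beta$. Then
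$$u_n=a\alpha^n+b\beta^n .$$
We assume that the sequence is *non-degenerate*: $ab\alpha\beta\neq0$ and $\alpha/\beta$ is not a root of unity. Let $P(u)$ be the greatest prime factor of $u$, with $P(0)=P(\pm1)=1$.

### Previous results

Put $\mathcal L(n)=\exp\big(\log n/(104\log\log n)\big)$. To my knowledge, the best unconditional lower bounds are the following, all due to Stewart.

* If $a/b$ and $\alpha/\beta$ are multiplicatively dependent, then $P(u_n)>n\mathcal L(n)$ for all large $n$ [15, Theorem 1]. The case of Lucas sequences, which includes $2^n-1$, is in [13].
* For every sequence, $P(u_n)>n\mathcal L(n)$ outside a set of density zero [15, Theorem 2].
* For every sequence, $P(u_n)>n^{1/2}\mathcal L(n)$ for all large $n$ [14].

The gain $\mathcal L(n)$ is only $n^{o(1)}$. Bilu, Gun and Hong [4] and Hong [8] gave uniform versions of [13] of the same shape. Xie [17] obtains stronger bounds for varying bases, or for prime powers in place of primes. The $abc$ conjecture implies $P(2^n-1)>n^{2-\varepsilon}$ for large $n$ [10]. The subexponential $abc$ inequality announced in [20] gives $\log\operatorname{rad}(2^n-1)\gg\log n\log\log n$, which does not by itself give a power saving.

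### New results

We improve all three bounds by a power of $n$.

**Theorem 1.** *Let $(u_n)$ be non-degenerate. Put $m=[\mathbb Q(\alpha):\mathbb Q]\in\{1,2\}$ and $\delta=1/(240m)$.*

**(a)** *If $a/b$ and $\alpha/\beta$ are multiplicatively dependent, then for every $\varepsilon>0$*
$$P(u_n)\gg n^{2/(2-\delta)-\varepsilon}.$$
*In particular, for all large $n$ we have $P(u_n)>n^{1.001}$, and $P(u_n)>n^{1.002}$ if $m=1$.*

**(b)** *For every sequence and all $y\ge2$,*
$$\#\{n:P(u_n)\le y\}\ll y^{1-\delta/2}\log y .$$
*In particular, $P(u_n)>n^{1.001}$ for all but $O(x^{0.99996})$ integers $n\le x$.*

**(c)** *For every sequence, $P(u_n)\gg n^{1/(2-\delta)}$. In particular, $P(u_n)>n^{0.5005}$ for all large $n$.*

*All constants are effectively computable in terms of the sequence and $\varepsilon$.*

Theorem 1 is deduced from the following estimate.

**Theorem 2.** *Let $F$ be a number field of degree $m\le2$. Let $\alpha_1,\dots,\alpha_r\in F^*$, all of norm $1$ if $m=2$. There is an effectively computable $p_0$, depending on $F$ and the $\alpha_i$, with the following property. If $\mathfrak p$ is a prime of $F$ above a prime $p>p_0$, and $\xi=\alpha_1^{b_1}\cdots\alpha_r^{b_r}\ne1$ with integers $|b_i|\le\exp((\log p)^2)$, then*
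$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le p^{\,1-1/(240m)} .$$

For example, $\operatorname{ord}_p(2^{p-1}-1)\le p^{239/240}$ for large $p$. The corresponding estimates in [13, 14], which rest on Yu [19], save only a factor $\exp(c\log p/\log\log p)$. I have not optimised the exponents.

### Method and credits

Stewart's idea in [13] is to insert $k$ small auxiliary primes into the linear form. This saves a factor of about $(\log p/(Ck\log k))^k$, where $\log k$ is the typical height of those primes. We use instead $S$-units in a field of degree $\asymp k$ with bounded root discriminant and $\asymp k$ primes of bounded norm. This replaces $\log k$ by a constant, and $k\asymp\log p$ then saves a power of $p$.

This use of towers is inspired by OpenAI's disproof of the unit distance conjecture; see [1, 12]. The device of bounding residue degrees in a tower is due to Hajir, Maire and Ramakrishna [7].

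Yu's bounds involve the product of the heights of a set of generators. In our fields we control instead the number of elements of bounded height. Section 3 therefore proves an estimate that depends only on such a count, using Baker's method with Kummer descent (compare [16]). Section 4 constructs the auxiliary numbers, and Section 5 proves Theorem 2. Section 6 deduces Theorem 1, following Stewart's general plan.

## 2. Notation and quoted results

Let $E$ be a number field of degree $D$ and discriminant $\Delta_E$. For a place $w$, let $\|x\|_w$ be $|\sigma x|$, $|\sigma x|^2$ or $\mathrm N\mathfrak q^{-\operatorname{ord}_{\mathfrak q}x}$, according as $w$ is real, complex or finite. Let $h$ be the absolute logarithmic Weil height, and put
$$h_E(x)=Dh(x)=\tfrac12\sum_w\big|\log\|x\|_w\big| .$$
For a finite non-empty set $X\subset E^*$ put
$$H_E(X)=\max_{\epsilon=\pm1}\ \sum_w\log\max_{x\in X}\|x^{\epsilon}\|_w .$$
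This quantity is monotone in $X$ and is unchanged when $X$ is multiplied by an element of $E^*$. We have $H_E(XY)\le H_E(X)+H_E(Y)$ and $H_{E'}(X)=[E':E]H_E(X)$. If $1\in X$, then $h_E(x)\le H_E(X)$ for all $x\in X$.

Suppose that $X$ consists of units at a prime $\mathfrak P$, and that $\omega=\sum_{x\in X}a_xx\ne0$ with $a_x\in\mathbb Z$. The product formula gives Liouville's inequality
$$\operatorname{ord}_{\mathfrak P}(\omega)\log \mathrm N\mathfrak P\le H_E(X)+D\log\sum_x|a_x| .\tag{1}$$

We use the following published results.

**(Q1) Siegel's lemma** (Bombieri–Vaaler; [5, Theorem 2.9.19]). Consider $N_1$ homogeneous linear equations over $E$ in $N_2>DN_1$ unknowns. Suppose each non-zero row $(a_i)$ satisfies $\sum_w\log\max_i\|a_i\|_w\le B$. Then there is a non-zero solution $(c_i)$ in rational integers with
$$\log\max|c_i|\le\frac{N_1}{N_2-DN_1}\Big(B+\frac D2\log N_2\Big).$$

**(Q2) Dobrowolski's bound** [6]. If $x\in E^*$ is not a root of unity, then $h_E(x)\gg(\log 3D)^{-3}$, with an absolute effective constant.

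**(Q3) Shafarevich and Golod–Shafarevich** [9, Chapters 7 and 11]. Let $\Sigma$ be a set of $g$ odd primes. The Galois group of the maximal pro-2 extension of $\mathbb Q$ unramified outside $\Sigma\cup\{\infty\}$ has generator rank $g$ and relation rank at most $g+1$. A pro-2 group with generator rank $g\geq1$ and fewer than $g^2/4$ relations is infinite.

**(Q4) Prime counts.** For $x\ge17$ we have $\pi(x)>x/\log x$ and $\sum_{q\le x}\log q<1.01624x$ [11]. For $x\ge1250$ and $5\nmid j$ we have $\pi(x;5,j)>x/(4\log x)$ [3].

**(Q5) Linear forms in logarithms** [2, 18]. Fix a number field $F$ and $\alpha_1,\alpha_2\in F^*$. Let $\xi=\alpha_1^{b_1}\alpha_2^{b_2}\ne1$ with $|b_i|\le B$ and $B\ge3$. Then $-\log\|\xi-1\|_w\le C\log B$ at infinite places, and $\operatorname{ord}_{\mathfrak p}(\xi-1)\le C\,\mathrm N\mathfrak p\log B$ for every prime $\mathfrak p$. Here $C=C(F,\alpha_1,\alpha_2)$ is effective.

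## 3. A valuation bound from a count of elements

**Lemma 3.** *Let $p\ge7$, and let $v$ be the valuation on a finite extension of $\mathbb Q_p$ with $v(p)=1$. Put $\theta=1-1/(p-1)$, and let $g(z)=\sum a_nz^n$ with $v(a_n)\ge\theta n$. Let $R,T$ be positive integers. For each integer $s$ with $|s|\le R$, let $m_s\in\{0,\dots,T\}$, and suppose that $v(g^{(i)}(s))\ge4RT$ for $0\le i<m_s$. Then*
$$v(g(z))\ge\theta\sum_sm_s\qquad(z\in\mathbb Z_p).$$

*Proof.* Let $W=\prod_s(z-s)^{m_s}$, of degree $M=\sum m_s\le3RT$. Dividing each $z^n$ by $W$ gives $g=WQ+G$. Here $G$ is a polynomial of degree less than $M$, and the coefficients of $Q$ tend to zero and have valuation at least $\theta M$. It suffices to show that $v(G(z))\ge3RT$ on $\mathbb Z_p$.

Put $W_s=W/(z-s)^{m_s}$. By partial fractions,
$$G(z)=\sum_sW_s(z)\sum_{i<m_s}b_{s,i}(z-s)^i,$$
where the $b_{s,i}$ are the Taylor coefficients of $G/W_s$ at $s$. Since $G^{(i)}(s)=g^{(i)}(s)$ for $i<m_s$, the relevant Taylor coefficients of $G$ have valuation at least $4RT-T/(p-1)$.

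Let $\mu=v((2R)!)\le2R/(p-1)$. The product $\prod_{s'\ne s}|s-s'|=(R+s)!\,(R-s)!$ divides $(2R)!$. Hence $v(W_s(s))\le T\mu$ and $v(s-s')\le\mu$. The Taylor coefficients of $1/W_s$ at $s$ of order less than $T$ therefore have valuation at least $-2T\mu$. Thus $v(b_{s,i})\ge4RT-5RT/(p-1)\ge3RT$. ∎

**Proposition 4.** *Let $k$ be an integer exceeding an absolute effective constant. Let $E$ be a number field of degree $D$, let $\mathfrak P$ be an unramified prime of $E$ above a prime $p\ge k$, and put $L=\log\mathrm N\mathfrak P$. Let $X\subset E^*$ be a finite set containing $1$, and let $\xi\in E^*\setminus\{1\}$. Suppose that $\xi$ and all elements of $X$ are $\equiv1\pmod{\mathfrak P}$, and that together they generate a group of rank at most $k$. Let $H\ge H_E(X)$, and assume that*
$$D,L\le k^3,\qquad k^8\le H\le e^{k^3},\qquad h_E(\xi)\le e^{k^3},$$
$$|X|\ge(1.9H/L)^{k-1}.\tag{2}$$
*Then $\operatorname{ord}_{\mathfrak P}(\xi-1)\le k^{14}2^kH$.*

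*Proof.* Write $v=\operatorname{ord}_{\mathfrak P}$. All estimates below hold for sufficiently large $k$, uniformly in the other data.

**Step 1: coordinates.** Let $\Lambda$ be the group of all $y\in E^*$ with $y\equiv1\pmod{\mathfrak P}$ which have a positive power in $\langle X,\xi\rangle$. It is finitely generated, by the $S$-unit theorem. As $\mathfrak P$ is unramified and $p>2$, the $\mathfrak P$-adic logarithm satisfies $v(\log y)=v(y-1)$ on $\Lambda$. So $\Lambda$ is free, of some rank $r\le k$.

By (Q2), $h_E(y)\ge1/k$ for $y\in\Lambda\setminus\{1\}$. Under the logarithmic embedding, $h_E$ is a norm on a real space of dimension $r$. Packing balls of radius $1/(2k)$ gives
$$\#\{y\in\Lambda:h_E(y)\le Y\}\le(1+2kY)^k.\tag{3}$$
In particular $|X|\le e^{2k^4}$.

Write $\xi=\xi_0^{l}$ with $\xi_0$ primitive in $\Lambda$ and $1\le l\le ke^{k^3}$. Put $U=v(\xi_0-1)$. Then $v(\xi-1)=U+v(l)\le U+2k^3$. It therefore suffices to derive a contradiction from
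$$U\ge16k^{13}2^kH.\tag{4}$$

Choose $x_2,\dots,x_r\in X$ so that $\xi_0,x_2,\dots,x_r$ are independent, and identify $\Lambda$ with $\mathbb Z^r$. For $2\le i\le r$, let $\psi_i(y)$ be the determinant of $(\xi_0,x_2,\dots,x_r)$ with $x_i$ replaced by $y$. These integer-valued forms are a basis for the linear forms vanishing at $\xi_0$. For $x\in X$, the number $|\psi_i(x)|$ is either zero or the number of lattice points in a half-open parallelepiped on which $h_E\le ke^{k^3}$. So (3) gives
$$|\psi_i(x)|\le e^{2k^4}\qquad(x\in X).\tag{5}$$

Choose a homomorphism $\psi_1:\Lambda\to\mathbb Z$ with $\psi_1(\xi_0)=1$. The homomorphism $y\mapsto\log y-\psi_1(y)\log\xi_0$ vanishes at $\xi_0$. Hence there are $\eta_2,\dots,\eta_r\in E_{\mathfrak P}$ with
$$v\Big(\log y-\sum_{i\ge2}\eta_i\psi_i(y)\Big)\ge U\qquad(y\in\Lambda).\tag{6}$$
For $\mathbf t=(t_2,\dots,t_r)\in\mathbb Z_{\ge0}^{r-1}$, write $\psi(x)^{\mathbf t}=\prod_{i\ge2}\psi_i(x)^{t_i}$ and $|\mathbf t|=\sum t_i$.

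**Step 2: parameters.** Put
$$A=H/L,\qquad T=\lfloor0.698kA\rfloor,\qquad S=4k^{12},\qquad R=2^kS,\qquad J=2k^3 .$$
Then $A\ge k^5$, and $U\ge4RT$ by (4). For $0\le j<J$ put
$$A_j=(2^{-j}+k^{-4})A,\qquad\tau_j=\lceil0.501A_j\rceil,$$
and let $a_j$ be the least integer with $(1+1/\tau_j)^{a_j}\ge2^k$. Define $T_0=T$ and $T_{j+1}=T_j-2\tau_j-a_j$.

We have $A_j\ge k$, $\sum_jA_j\le(2+2/k)A$ and $a_j\le(\tau_j+1)k\log2+1$. Hence
$$\sum_{j<J}(2\tau_j+a_j)\le(1.002\log2+o(1))kA<T,$$
because $1.002\log2<0.695$. So $T_J\ge0$.

**Step 3: auxiliary functions.** Consider the following equations in unknowns $c_x$:
$$\sum_{x\in X}c_x\psi(x)^{\mathbf t}x^s=0\qquad(s\text{ odd},\ |s|\le S,\ |\mathbf t|\le T).\tag{7}$$
Since $0.698e<1.898$, their number is at most
$$S\binom{T+k-1}{k-1}\le S\Big(e+\frac{eT}{k-1}\Big)^{k-1}\le S(1.898A)^{k-1}.$$
By (2), the ratio of the number of equations to $|X|$ is exponentially small in $k$. By (5), we may apply (Q1) with $B=SH+2Dk^4T\le k^{13}H$. We get a non-zero integer solution with $\log\max|c_x|\le H$. Consequently, for $|\mathbf t|\le T$,
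$$D\log\sum_x|c_x\psi(x)^{\mathbf t}|\le k^3(2k^4+H+2k^4T)\le k^{-4}SH.\tag{8}$$

Fix $x_0\in X$ with $c_{x_0}\ne0$. Let $X_j$ be the set of $x\in X$ such that $x/x_0=y_j(x)^{2^j}$ for some $y_j(x)\in\Lambda$, which is then unique. We have $H_E(y_j(X_j))\le2^{-j}H$. For $z\in\mathbb Z_p$ define
$$f_{j,\mathbf t}(z)=\sum_{x\in X_j}c_x\psi(x)^{\mathbf t}\exp\big(z\log y_j(x)\big).$$
These power series satisfy the coefficient condition of Lemma 3. We need two facts about them.

First, let $s\in\mathbb Z$ and $|\mathbf t|\le T$. By (1) and (8),
$$f_{j,\mathbf t}(s)\ne0\quad\Longrightarrow\quad v(f_{j,\mathbf t}(s))\le A_j\max(|s|,S).\tag{9}$$

Second, by (6), $\log y_j(x)=2^{-j}(\log x-\log x_0)$ is congruent modulo $p^U$ to a fixed affine function of $\psi_2(x),\dots,\psi_r(x)$. Both sides of this congruence are integral, so we may raise it to the $i$-th power. For $s\in\mathbb Z$ this gives
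$$f_{j,\mathbf t'}(s)=0\ \text{ for all }|\mathbf t'|\le|\mathbf t|+i\quad\Longrightarrow\quad v\big(f^{(i)}_{j,\mathbf t}(s)\big)\ge U.\tag{10}$$

We now prove by induction on $j\le J$ that
$$f_{j,\mathbf t}(s)=0\qquad(s\text{ odd},\ |s|\le S,\ |\mathbf t|\le T_j).\tag{11}$$
For $j=0$ this is (7). Assume (11) for some $j<J$.

**Step 4: extrapolation.** Write $\tau=\tau_j$ and $R_a=S(1+1/\tau)^a$. We claim that, for $0\le a\le a_j$,
$$v(f_{j,\mathbf t}(z))>A_jR_a\qquad(z\in\mathbb Z_p,\ |\mathbf t|\le T_j-2\tau-a).\tag{12}$$
By (9), statement (12) implies that $f_{j,\mathbf t}(s)=0$ for these $\mathbf t$ and all integers $|s|\le R_a$.

Assume (12) for all indices less than $a$, and let $|\mathbf t|\le T_j-2\tau-a$. By (10), we have $v(f_{j,\mathbf t}^{(i)}(s))\ge U$ for the following pairs $(s,i)$:

* $0\le i<a$ and $|s|\le R_{a-1-i}$, by (12) with index $a-1-i$;
* $a\le i<a+2\tau$ and $s$ odd with $|s|\le S$, by (11).

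All these $s$ satisfy $|s|\le R$. For each $s$, the admissible $i$ form an initial segment of length at most $T$. Since $\sum_{b<a}R_b=\tau(R_a-S)$, the number of pairs is at least
$$\sum_{b<a}(2R_b-1)+2\tau S\ge(2-1/S)\tau R_a .$$
Lemma 3 gives $v(f_{j,\mathbf t}(z))\ge\theta(2-1/S)\tau R_a$. This exceeds $A_jR_a$, because $\tau\ge0.501A_j$ and $p\ge k$ is large. This proves (12).

**Step 5: descent.** For $y\in\Lambda$ put $\sqrt y=\exp(\frac12\log y)\in E_{\mathfrak P}$. Let $E'\subset E_{\mathfrak P}$ be the field generated over $E$ by these square roots. Then $[E':E]\le2^k$, and the prime of $E'$ given by this embedding has completion $E_{\mathfrak P}$.

Let $s$ be odd with $|s|\le S$, and let $|\mathbf t|\le T_{j+1}$. Consider
$$f_{j,\mathbf t}(s/2)=\sum_{x\in X_j}c_x\psi(x)^{\mathbf t}\Big(\sqrt{y_j(x)}\Big)^{s}\in E' .$$
If this were non-zero, then (1), applied in $E'$, and (8) would bound its valuation by $2^kSA_j\le A_jR_{a_j}$. That contradicts (12), so the sum vanishes.

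Now take its trace to $E$. As $s$ is odd, each term with $\sqrt{y_j(x)}\notin E$ has trace zero. Since $\sqrt{y_j(x)}\equiv1\pmod{\mathfrak P}$, this square root lies in $E$ exactly when it lies in $\Lambda$. That happens exactly when $x\in X_{j+1}$, and the square root is then $y_{j+1}(x)$. The trace is therefore $[E':E]f_{j+1,\mathbf t}(s)$. This proves (11) for $j+1$.

**Step 6: conclusion.** For $x\in X_J$ we have $h_E(y_J(x))\le2^{-J}H<1/k$, so $x=x_0$. Thus (11) gives $c_{x_0}=f_{J,\mathbf 0}(1)=0$, a contradiction. ∎

## 4. The auxiliary numbers

Throughout this section $d\ge2$ is a power of $2$,
$$\nu=670000\,d,$$
$p>e^{\nu}$ is a prime, and $f\in\{1,2\}$. **If $f=2$, we assume that some integer $\ell$ with $|\ell|\le e^d$ is a quadratic non-residue modulo $p$.** The case $f=2$ is needed only for primes inert in $F$.

**Lemma 5.** *There are number fields $K\subseteq M$ with $[K:\mathbb Q]=d$ and $[M:K]=f$ such that:*

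1. *$K$ has an unramified prime $\mathfrak p$ of norm $p$, which is inert in $M$ if $f=2$;*
2. *at least $\nu$ primes of $K$ have norm at most $10^{16}$ and split completely in $M$;*
3. *$2^{fd}|\Delta_M|\le e^{0.16\nu}$.*

*Proof.* If $f=2$, we may take $\ell$ to be $-1$ or a prime. Let $\Sigma$ be the set of odd primes up to $35000$. By (Q4), $g=|\Sigma|\ge3344$ and $\sum_{q\in\Sigma}\log q<35600$. Also by (Q4), each non-zero class modulo $5$ contains at least $1350000$ primes in $(35000,10^8]$. Choose a set $Q$ of primes in this interval as follows.

* If $f=2$ and $p\equiv1\pmod5$, take $2700000$ primes $\equiv\pm2\pmod5$.
* Otherwise, take $1350000$ primes $\equiv1\pmod 5$.

**The field $K$.** In the Galois group of (Q3), impose the relations $\mathrm{Frob}_q^2=1$ for $q\in Q\cup\{p\}$. If $f=2$ and $\ell$ is a prime outside $\Sigma$, impose this for $q=\ell$ too. These relations are squares, so they change neither the generator rank nor the set of quadratic subfields. The total number of relations is at most $g+2700003<g^2/4$. The quotient therefore defines an infinite extension of $\mathbb Q$, which contains $\sqrt5$.

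Take a finite Galois subextension of degree at least $2d$ containing $\sqrt5$. Let $\sigma$ be a Frobenius element at $p$, which has order at most $2$. In a finite 2-group, any chain of subgroups can be refined to one with successive indices $2$. So $\sigma$ lies in a subgroup of index $d$. If $p\equiv\pm1\pmod5$, we choose this subgroup to fix $\sqrt5$.

Let $K$ be its fixed field. Then $K$ has an unramified prime $\mathfrak p$ of norm $p$. All ramification is tame, so
$$|\Delta_K|\le e^{35600d}.$$
Each $q\in Q$ has at least $d/2$ primes of $K$ above it, each of norm at most $q^2\le10^{16}$. If $f=1$, we take $M=K$ and are done.

**The field $M$ when $f=2$.** Put $\eta=-(5+\sqrt5)/2$. Then $\eta$ divides $5$ and $\mathbb Q(\sqrt\eta)=\mathbb Q(\zeta_5)$.

If $p\equiv\pm2\pmod5$, take $M=K(\sqrt5)$. If $p\equiv-1\pmod5$, take $M=K(\sqrt\eta)=K(\zeta_5)$. In both cases $\mathfrak p$ is inert, and the primes above $Q$, of which there are at least $675000d$, all split. In these cases put $\mathfrak c=\mathcal O_K$.

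Suppose now that $p\equiv1\pmod5$. We first find a non-residue $\beta$ modulo $\mathfrak p$ whose prime support has small norm. If $\ell=-1$, take $\beta=-1$ and $\mathfrak c=\mathcal O_K$. Otherwise factor $\ell\mathcal O_K=\mathfrak l_1\cdots\mathfrak l_t$ into primes. By the construction of $K$,
$$\mathrm N\mathfrak l_i\le\max(35000^d,\ell^2)\le e^{11d}.$$
By Minkowski's bound, the class of $\mathfrak l_1\cdots\mathfrak l_i$ contains an integral ideal $\mathfrak a_i$ of norm at most $|\Delta_K|^{1/2}$. We take $\mathfrak a_0=\mathfrak a_t=\mathcal O_K$. Choose generators $\beta_i$ of the principal ideals $\mathfrak a_{i-1}\mathfrak l_i\mathfrak a_i^{-1}$ with $\prod\beta_i=\ell$.

The ideals $\mathfrak a_i$ and $\mathfrak l_i$ have norm less than $p$, so the $\beta_i$ are units at $\mathfrak p$. Their product is a non-residue modulo $\mathfrak p$, and hence so is some $\beta=\beta_i$. Put $\mathfrak c=\mathfrak a_{i-1}\mathfrak l_i\mathfrak a_i$, so that $\mathrm N\mathfrak c\le e^{35611d}$.

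As $\mathrm N\mathfrak p\equiv1\pmod5$, the number $\eta$ is a square modulo $\mathfrak p$. So $\mathfrak p$ is inert in both $K(\sqrt\beta)$ and $K(\sqrt{\beta\eta})$. Because $\sqrt5\in K$, a prime $\mathfrak q$ above $q\in Q$ has norm $q^2\equiv-1\pmod5$. So $\eta$ is a non-square modulo $\mathfrak q$. If $\mathfrak q\nmid\mathfrak c$, it follows that $\mathfrak q$ splits in exactly one of these two fields.

There are at least $1350000d$ primes above $Q$, and at most $35611d/\log35000<3500d$ of them divide $\mathfrak c$. So at least $\nu$ of them split in one of the two fields. Let $M$ be that field.

In all cases the relative discriminant of $M/K$ divides $20\mathfrak c$. Hence
$$4^d|\Delta_M|\le80^d\Delta_K^2\,\mathrm N\mathfrak c\le e^{106816d}\le e^{0.16\nu}.\qquad∎$$

**Proposition 6.** *Suppose that $d$ exceeds an absolute effective constant. Let $M$ be as in Lemma 5, and let $\mathfrak p_M=\mathfrak p\mathcal O_M$, an unramified prime of norm $p^f$. For every $H\ge\nu^2$ there is a finite set $Z\subset M^*$ of units at $\mathfrak p_M$, generating a group of rank at most $\nu$, with*
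$$H_M(Z)\le H,\qquad|Z|\ge\Big(\frac{2H}{43.5f\nu}\Big)^{\nu}.$$
*If $f=2$, then $z^{p+1}\equiv1\pmod{\mathfrak p_M}$ for all $z\in Z$.*

*Proof.* We choose a set $V$ of places of $M$.

* If $f=1$, take all infinite places and enough primes from Lemma 5(2) to make $|V|=\nu+1$.
* If $f=2$, take all infinite places of $K$ that split in $M$, and enough primes from Lemma 5(2) to make $\nu$ places of $K$. Let $V$ consist of one place of $M$ above each.

Put $\lambda=36.85>\log10^{16}$ and $Y=0.999H/(f\nu)$. For $w\in V$, let $\lambda_w=\log\mathrm Nw$ if $w$ is finite and $\lambda_w=\lambda$ if $w$ is infinite. Let $\mathcal G$ be the set of vectors $y=(y_w)$ with $y_w\in\lambda_w\mathbb Z\cap[-Y,Y]$ for $w\in V$ and $y_w=0$ for $w\notin V$. Then
$$|\mathcal G|\ge(2Y/\lambda-1)^{|V|}.$$
Write $\deg y=\sum_wy_w$. For infinite $w$ put $\pi_w=[M_w:\mathbb R]/[M:\mathbb Q]$, so that $\sum\pi_w=1$.

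**Colouring.** For $y\in\mathcal G$, put $\tilde y_w=y_w$ at finite places, and
$$\tilde y_w=y_w+\pi_w\big(\tfrac12\log|\Delta_M|-\deg y\big)$$
at infinite places. Then $\sum\tilde y_w=\frac12\log|\Delta_M|$. By Minkowski's convex body theorem there is $a_y\in M^*$ such that
$$e_w:=\tilde y_w-\log\|a_y\|_w\ge0\quad\text{for all }w.$$
The product formula gives $\sum e_w=\frac12\log|\Delta_M|$.

Let $\mathfrak b$ be the integral ideal with $e_w=\operatorname{ord}_w(\mathfrak b)\log\mathrm Nw$ for all finite $w$. Colour $y$ by $\mathfrak b$ together with the integers $j_w=\lfloor e_w\rfloor\ge0$ for infinite $w$. Every colour satisfies $\mathrm N\mathfrak b^{\,2}\,e^{2\sum j_w}\le|\Delta_M|$. So the number of colours is at most
$$|\Delta_M|\,\zeta_M(2)\,(1-e^{-2})^{-fd}\le2^{fd}|\Delta_M|\le e^{0.16\nu},$$
where we used $\zeta_M(2)\le\zeta(2)^{fd}$. If $y$ and $y'$ have the same colour, then
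$$\log\|a_y/a_{y'}\|_w=\begin{cases}y_w-y'_w&(w\text{ finite}),\\ y_w-y'_w-\pi_w(\deg y-\deg y')+\epsilon_w&(w\text{ infinite}),\end{cases}\tag{13}$$
with $|\epsilon_w|<1$.

**The case $f=1$.** By Chebyshev's inequality, at least half of the $y\in\mathcal G$ satisfy $|\deg y|\le2\sqrt\nu\,Y$. Among these, take a largest subset $\mathcal G'$ on which the colour and $\lfloor\deg y\rfloor$ are both constant. Then
$$|\mathcal G'|\ge|\mathcal G|\,e^{-0.16\nu}/(10\sqrt\nu\,Y).$$
Fix $y^0\in\mathcal G'$, and let $Z$ consist of the numbers $z_y=a_y/a_{y^0}$ for $y\in\mathcal G'$. By (13), these are $V$-units, so they generate a group of rank at most $\nu$. Also by (13),
$$\big|\log\|z_y/z_{y'}\|_w-(y_w-y'_w)\big|<2\qquad(w\in V),\tag{14}$$
and the left side is zero for finite $w$. Hence the $z_y$ are distinct, and
$$H_M(Z)\le(\nu+1)(Y+2)+|\deg y^0|\le H$$
for large $d$.

**The case $f=2$.** Let $\iota$ be the non-trivial automorphism of $M/K$. Let $\mathcal G'$ be a largest colour class, and fix $y^0\in\mathcal G'$. Let $Z$ consist of the numbers
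$$z_y=\frac{a_y/a_{y^0}}{\iota(a_y/a_{y^0})}\qquad(y\in\mathcal G').$$
Subtract (13) at $\iota w$ from (13) at $w$. The degree terms cancel, so (14) holds again, with left side zero for finite $w$. Hence the $z_y$ are distinct.

Moreover $\|z_y\|_{\iota w}=\|z_y\|_w^{-1}$ for all $w$, and $\|z_y\|_w=1$ for $w\notin V\cup\iota V$. The logarithmic embedding thus maps $\langle Z\rangle$, with finite kernel, to a discrete subgroup of a space of dimension $\nu$. So the rank is at most $\nu$, and
$$H_M(Z)\le\nu(2Y+4)\le H.$$
Since $z_y\,\iota z_y=1$, and $\iota$ acts as the $p$-th power map modulo $\mathfrak p_M$, we have $z_y^{p+1}\equiv1\pmod{\mathfrak p_M}$.

In both cases $|Z|\ge\big((1-o(1))\,2Ye^{-0.16}/\lambda\big)^\nu$ as $d\to\infty$, uniformly for $H\ge\nu^2$. The proposition follows because $\lambda e^{0.16}/0.999<43.3$. ∎

## 5. Proof of Theorem 2

Let $p$ be large. Then $p$ is unramified in $F$ and the $\alpha_i$ are units at $\mathfrak p$. We may assume that $\xi\equiv1\pmod{\mathfrak p}$. Let $f$ be the residue degree of $\mathfrak p$. Put
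$$\kappa=\frac{\log p}{83m},$$
and choose a power $d$ of $2$ such that $\nu=670000d$ satisfies $\kappa/4<\nu\le\kappa/2$. If $f=2$, then $\ell=\Delta_F$ is a non-residue modulo $p$, and $|\ell|\le e^d$ for large $p$. So Section 4 applies.

Embed $F$ and $M$ in the unramified extension of $\mathbb Q_p$ of degree $f$, by means of $\mathfrak p$ and $\mathfrak p_M$. Let $E$ be their compositum there, and let $\mathfrak P$ be the corresponding prime of $E$. Then $\mathfrak P$ is unramified, and
$$L=\log\mathrm N\mathfrak P=f\log p,\qquad[E:M]\le m,\qquad D=[E:\mathbb Q]\le4d\le\log p.$$
Define
$$A=(2\log p)^r\,p\,\Big(\frac{\nu}{2\kappa}\Big)^{\nu},\qquad H=LA .$$
Since $8^{-\kappa/2}\le(\nu/2\kappa)^\nu\le1$, we have $p^{1/2}\le A\le p^2$.

Apply Proposition 6 with $0.999H/m$ in place of $H$. We obtain a set $Z$ with $H_E(Z)\le0.999H$ and
$$|Z|\ge\Big(\frac{1.998\cdot83\,\kappa A}{43.5\,\nu}\Big)^\nu\ge(1.9A)^\nu\Big(\frac{2\kappa}{\nu}\Big)^\nu .$$

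Renumber so that $\alpha_1,\dots,\alpha_s$ is a maximal subset of the $\alpha_i$ that is multiplicatively independent modulo $\langle Z\rangle$; possibly $s=0$. Put $k=\nu+s$. The group $\langle Z,\alpha_1,\dots,\alpha_r\rangle$ has rank at most $k$. The numbers
$$z\alpha_1^{e_1}\cdots\alpha_s^{e_s}\qquad\big(z\in Z,\ \ 0\le e_i\le H/(\log p)^2\big)$$
are distinct. They form a set $X'$ with $|X'|\ge|Z|(A/\log p)^s$ and
$$H_E(X')\le0.999H+O\big(DH/(\log p)^2\big)\le H.$$

The residues of $X'$ modulo $\mathfrak P$ lie in $\mathbb F_p^*$ if $f=1$. If $f=2$, they lie in the subgroup of order $p+1$ of $\mathbb F_{p^2}^*$, because the $\alpha_i$ have norm $1$. Take the elements of $X'$ in a most popular residue class and divide them by one of their number. This gives a set $X$ containing $1$, whose elements are all $\equiv1\pmod{\mathfrak P}$, with $H_E(X)\le H$ and
$$|X|\ge\frac{(1.9A)^k\,(2\kappa/\nu)^\nu}{(p+1)(1.9\log p)^s}\ge(1.9A)^{k-1}.$$

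This is (2). The other hypotheses of Proposition 4 hold for large $p$, because $k\asymp\log p$, $\log H\asymp\log p$ and $h_E(\xi)\le\exp(2(\log p)^2)$. Therefore
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le k^{14}2^kLA\ll(\log p)^{r+15}\,p\,(\nu/\kappa)^\nu .$$
For $1/4\le t\le1/2$ we have $t^t\le2^{-1/2}$. Hence
$$(\nu/\kappa)^\nu\le2^{-\kappa/2}=p^{-(\log2)/(166m)}.$$
Since $166/\log2<239.5$, the theorem follows. ∎

## 6. Proof of Theorem 1

Put $F=\mathbb Q(\alpha)$, $\gamma=\alpha/\beta$, $c=-a/b$ and $\xi_n=c\gamma^n$. Then
$$u_n=-b\beta^n(\xi_n-1).$$
We have $h(\gamma)>0$ and $h(\xi_n)=nh(\gamma)+O(1)$. In particular $\xi_n\ne1$ for large $n$.

Let $\Gamma=\langle c,\gamma\rangle$. If $m=2$, conjugation interchanges $\alpha$ with $\beta$ and $a$ with $b$. It therefore inverts every element of $\Gamma$, so these elements have norm $1$.

For large $p$ and $\xi\in\Gamma\setminus\{1\}$, it follows that $v_p(\xi-1):=\operatorname{ord}_{\mathfrak p}(\xi-1)\ge0$ does not depend on the choice of $\mathfrak p\mid p$. For such $p$ we also have $v_p(\xi_n-1)=\operatorname{ord}_pu_n$, and the image of $\Gamma$ modulo $\mathfrak p$ has order dividing $p-1$ or $p+1$.

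**Lemma 7.** *Let $N$ be large, and let $\xi=c^{b_1}\gamma^{b_2}\ne1$ with $|b_i|\le N^2$. Then*
$$v_p(\xi-1)\le p^{1-\delta}\qquad(p>N^{1/10}),\tag{15}$$
$$\sum_{p>N^{1/10}}v_p(\xi-1)\log p=h(\xi)+O(N^{1/2}).\tag{16}$$

*Proof.* Since $N^2\le p^{20}\le\exp((\log p)^2)$, (15) follows from Theorem 2. Next,
$$\sum_w\log\max\big(1,\|\xi-1\|_w^{-1}\big)=m\,h(\xi-1)=m\,h(\xi)+O(1).$$
By (Q5), the infinite places and the places above primes $p\le N^{1/10}$ contribute $O(N^{3/10}(\log N)^2)$. The places above a larger prime $p$ contribute $m\,v_p(\xi-1)\log p$. ∎

### Proof of (c)

Apply Lemma 7 with $N=n$ and $\xi=\xi_n$. With Chebyshev's bound this gives
$$n\ll\sum_{p\le P(u_n)}p^{1-\delta}\log p\ll P(u_n)^{2-\delta}.$$
Finally, $1/(2-\delta)\ge480/959>0.5005$. ∎

### Proof of (a)

Here $\Gamma$ has rank one, so it is the product of its torsion subgroup and an infinite cyclic group $\langle\rho\rangle$. Replacing $\rho$ by $\rho^{-1}$ if necessary, we have
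$$\xi_n=\zeta\rho^N,\qquad N=k_1n+k_0,$$
with fixed integers $k_1\ge1$ and $k_0$, and a root of unity $\zeta\in\Gamma$ depending on $n$.

Let $e\le6$ be the order of $\zeta$, and let $N'$ be the largest divisor of $N$ coprime to $e$. Choose a power $\zeta'$ of $\zeta$ with $\zeta'^{N'}=\zeta$. Put $\eta=\zeta'\rho^{N/N'}$, so that $\eta^{N'}=\xi_n$. Let $\Phi_{N'}$ be the cyclotomic polynomial. For $p>N^{1/10}$ put
$$w_p=\operatorname{ord}_{\mathfrak p}\Phi_{N'}(\eta)=\sum_{j\mid N'}\mu(N'/j)\,v_p(\eta^j-1).$$

Each $\eta^j$ here is a product of powers of $c$ and $\gamma$ with exponents $O(N)$, so Lemma 7 applies to it. By (15),
$$0\le w_p\le\operatorname{ord}_pu_n\le p^{1-\delta}.$$
By (16) and the divisor bound,
$$\sum_{p>N^{1/10}}w_p\log p=h(\rho)\,\frac{N\varphi(N')}{N'}+O(N^{2/3})\gg\varphi(N).$$
The primes dividing $N$ contribute at most $N^{1-\delta}\log N=o(\varphi(N))$ to this sum.

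Suppose that $p\nmid N$ and $w_p>0$. Then $\eta$ has order $N'$ modulo $\mathfrak p$. Also $\rho^N\equiv\zeta^{-1}$ has order $e$ modulo $\mathfrak p$. So for each prime $q\mid e$, the order of $\rho$ modulo $\mathfrak p$ is divisible by the full power of $q$ in $N$. Hence $N$ divides the order of the image of $\Gamma$, and $p\equiv\pm1\pmod N$.

Put $P=P(u_n)$. There are at most $2(P+1)/N$ such primes up to $P$. Therefore
$$N\varphi(N)\ll P^{2-\delta}\log P ,$$
which gives $P\gg n^{2/(2-\delta)-\varepsilon}$. The exponent $2/(2-\delta)$ equals $960/959>1.001$ if $m=2$, and $480/479>1.002$ if $m=1$. ∎

### Proof of (b)

We may assume that $y$ is large. Put $W=y^{1-\delta/2}$. For an integer $N\ge W$, let
$$\mathcal E_N=\{N<n\le2N:P(u_n)\le y\}.$$
We show that $|\mathcal E_N|\ll W$. All sums over $p$ below are restricted to $N^{1/10}<p\le y$. By (16),
$$N|\mathcal E_N|\ll\sum_p\log p\sum_{N<n\le2N}v_p(\xi_n-1).\tag{17}$$

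Let $t_p\le p+1$ be the order of $\gamma$ modulo $\mathfrak p$, and put $e_p=v_p(\gamma^{t_p}-1)$. By Theorem 2, $1\le e_p\le p^{1-\delta}$. We also have $v_p(\gamma^{it_p}-1)=e_p+\operatorname{ord}_pi$ for $i\ge1$.

Fix $j\ge1$. If $n_0$ is the least $n\in(N,2N]$ with $v_p(\xi_n-1)\ge j$, then every other such $n$ satisfies $v_p(\gamma^{n-n_0}-1)\ge j$. Summing over $j$ and using (15), we get
$$\sum_{N<n\le2N}v_p(\xi_n-1)\le p^{1-\delta}+\sum_{1\le l<N}v_p(\gamma^l-1)\le p^{1-\delta}+\frac{2Ne_p}{t_p}.\tag{18}$$

For each $t$ we have $\sum_{p:\,t_p=t}e_p\log p\le h(\gamma^t-1)\ll t$. Treating $t_p\le W$ and $t_p>W$ separately gives
$$\sum_p\frac{e_p\log p}{t_p}\ll W+\frac1W\sum_pp^{1-\delta}\log p\ll W.$$
So (17) and (18) give $N|\mathcal E_N|\ll W^2+NW$, and hence $|\mathcal E_N|\ll W$.

By (c), every $n$ with $P(u_n)\le y$ satisfies $n\ll y^2$. There are $O(W)$ indices $n\le\lceil W\rceil$, and the remaining ones lie in $O(\log y)$ dyadic intervals $(N,2N]$ with $N\ge W$. The total is therefore $O(W\log y)$.

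For the last assertion, take $y=x^{1.001}$ and note that $1.001\cdot959/960<0.99996$. ∎
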